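\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,mathtools}
\usepackage[margin=2.6cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\lcm}{lcm}

\title[The least density uncovered by moduli in {$(N,KN]$}]{The least density left uncovered by congruences with distinct moduli in $(N,KN]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\delta(N,K)$ be the least density of the integers that remain when one residue class is removed for each modulus in
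$(N,KN]$. Erd\H os and Graham conjectured that $\delta(N,K)$ is bounded below for fixed $K$ and large $N$. Filaseta, Ford,
Konyagin, Pomerance and Yu proved that $\delta(N,K)\sim1/K$ in a range $K\le N^{o(1)}$, and that this fails for very large
$K$. We find the size of the deviation from $1/K$, uniformly for all $K\ge1+1/\log N$:
\[
\delta(N,K)=K^{-1-\eta},\qquad\eta=\exp\Bigl(-\sqrt{2\log N\,\bigl(\log\log N+\log\log\log N+O(1)\bigr)}\,\Bigr).
\]
In particular the formula $\delta(N,K)\sim1/K$ holds until $\log\log K$ reaches
$(1+o(1))\sqrt{2\log N\log\log N}$, and no further. The lower bound for $\delta(N,K)$ is a form of the distortion method
that loses no constant in the exponent. The upper bound comes from partitions of $\Z$ into classes with smooth moduli,
which let classes of large total mass avoid a set that has already been removed.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

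Let $S$ be a finite set of integers greater than $1$, and remove from $\Z$ one residue class $A_d$ modulo $d$ for each
$d\in S$. Write $\delta^-(S)$ for the least possible density of what is left, and put
\[
\alpha(S)=\prod_{d\in S}\Bigl(1-\frac1d\Bigr),\qquad \delta(N,K)=\delta^-\bigl((N,KN]\cap\Z\bigr).
\]
Classes chosen at random leave the density $\alpha(S)$ on average. So $\delta^-(S)\le\alpha(S)$, and
$\delta(N,K)\le\lfloor N\rfloor/\lfloor KN\rfloor\sim1/K$. The problem is how much a deliberate choice can gain over a
random one. Erd\H os \cite{Erdos} asked in 1950 whether distinct moduli, all of them large, can cover $\Z$ completely.
Erd\H os and Graham \cite{EG} raised the density question, and conjectured that $\delta(N,K)\ge d_K>0$ for each $K>1$ and
all large $N$.

Filaseta, Ford, Konyagin, Pomerance and Yu \cite[Theorem~B]{FFKPY} proved this conjecture by showing that the gain is
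negligible: for fixed $c<\frac12$ and $N\to\infty$,
\begin{equation}\label{eq:FFKPY}
\delta^-(S)=(1+o(1))\,\alpha(S)\qquad\text{for all }S\subseteq(N,KN],
\end{equation}
provided that $\log K\le c\log N\log\log\log N/\log\log N$. They also showed that some condition on $K$ is needed, since
$\delta(N,K)\le K^{-1-1/(3N)}$ for large $K$ \cite[Theorem~6]{FFKPY}. This saving is felt only when $\log K\gg N$, which
leaves open where \eqref{eq:FFKPY} stops being true. Hough \cite{Hough} answered the question of Erd\H os by proving that
$\delta(N,K)>0$ for all $K$ once $N\ge10^{16}$. The distortion method of Balister, Bollob\'as, Morris, Sahasrabudhe and
Tiba \cite[Theorem~1.1]{BBMST} makes this quantitative, and gives $\delta(N,K)\ge(2K)^{-O(1)}$ for large $N$ and all
$K$; their general density bound \cite[Theorem~3.1]{BBMST} carries a factor of at least $2$ in the exponent.

\subsection{The result}
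Put
\[
\lambda=\log\log N+\log\log\log N,\qquad\Phi=\sqrt{2\lambda\log N},\qquad u=\sqrt{\frac{2\log N}\lambda}=\frac\Phi\lambda .
\]

\begin{theorem}\label{thm:A}
There are absolute constants $C$ and $N_0$ such that the following holds for $N\ge N_0$ and $K\ge1+1/\log N$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item Every set $S$ of integers in $(N,KN]$ satisfies
\[
\delta^-(S)\ge\alpha(S)\,K^{-\exp(-\Phi+Cu)}.
\]
\item For the whole interval,
\[
\delta(N,K)\le K^{-1-\exp(-\Phi-Cu)}.
\]
\end{enumerate}
\end{theorem}

Since $\lfloor N\rfloor/\lfloor KN\rfloor=K^{-1}e^{O(1/N)}$, the two parts together say that $\delta(N,K)=K^{-1-\eta}$ with
$\eta=\exp(-\Phi+O(u))$. This is the formula of the abstract. In terms of $L=\exp\sqrt{\log N\log\log N}$ it gives
$\eta=L^{-\sqrt2+o(1)}$, with no dependence on $K$. The first consequence is the range of validity of \eqref{eq:FFKPY}.

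\begin{corollary}\label{cor:range}
Let $N\ge N_0$ and $K>1$. If $\log\log K\le\Phi-(C+1)u$, then $\delta^-(S)=(1+O(e^{-u}))\,\alpha(S)$ for every
$S\subseteq(N,KN]$. If $\log\log K\ge\Phi+(C+1)u$, then $\delta(N,K)\le K^{-1}\exp(-e^u)$.
\end{corollary}

So \eqref{eq:FFKPY} breaks down at $\log K=L^{\sqrt2+o(1)}$. This is larger than every power of $\log N$ and smaller than
every power of $N$, so neither of the two bounds in \cite{FFKPY} is close to it. The second consequence is the next term
in the original problem of Erd\H os and Graham.

\begin{corollary}\label{cor:fixed}
For fixed $K>1$ and $N\to\infty$, the largest density that can be covered by residue classes with distinct moduli in
$(N,KN]$ is
\[
1-\frac1K+\exp\bigl(-\Phi+O(u)\bigr).
\]
\end{corollary}

For fixed $K$, Lemmas~3.4 and~4.1 of \cite{FFKPY} bound the last term from above by $L^{-1/\sqrt2+o(1)}$. Its true size
is the square of this, up to $L^{o(1)}$. Both corollaries follow at once from Theorem~\ref{thm:A} and
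$\delta^-(S)\le\alpha(S)$.

\subsection{The strategy}\label{sec:plan}

Call $H(S)=\sum_{d\in S}1/d$ the \emph{mass} of $S$. For large moduli $\alpha(S)$ is close to $e^{-H(S)}$, and the
interval $(N,KN]$ has mass about $\log K$.

\emph{The balance.} Suppose that disjoint classes remove a set $W$ of density $w$. Suppose also that further classes, of
mass $c$, avoid $W$ and are spread evenly over its complement. What remains has density
\[
(1-w)\,e^{-c/(1-w)}\approx e^{-w-c}\,e^{-cw},
\]
so the gain over a random choice is $e^{-cw}$. We take for $W$ classes whose moduli lie just above $N$ and have no prime
factor exceeding $y$. Their mass is about $\exp(-\lambda\log N/(2\log y))$. It turns out that a fraction of about $1/y$
of the remaining mass can be steered around $W$. The product of these two quantities is largest at $y=e^{\Phi/2}$, where
it equals $e^{-\Phi}$.

\emph{The obstruction.} The argument of \cite{FFKPY} conditions on the primes up to $y$. It pays once for the
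$y$-smooth moduli and once for the pairs of moduli that share a larger prime. The error is then the sum of the two
quantities above, where we need their product. The second payment is also additive, and it swamps $1/K$ when $K$ is
large. The distortion method has no additive error. But it bounds the distortion at each prime by its worst case, and
this multiplies the whole mass by a constant. The following three steps close the gap.

\begin{enumerate}[leftmargin=*,label=(\roman*)]
\item \emph{Telescoping the distortion} (\S\S\ref{sec:weight}--\ref{sec:lower}). We use the distorted measure of
\cite{BBMST}, except that heavily covered fibres are discarded. The measure of $A_d$ exceeds $1/d$ only by what was
actually removed at the primes dividing $d$. A prime $q$ divides a fraction $1/q$ of the moduli, so a modulus $n$ with
largest prime factor $P(n)$ is charged about $1/(nP(n))$ per unit of mass. This is the product we need.
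\item \emph{Partitions with smooth moduli} (\S\ref{sec:trees}). Erd\H os and Szemer\'edi \cite{ES} and Croot
\cite{Croot} built disjoint classes by letting the residue modulo one prime name the next prime of the modulus. We
complete this construction to a partition of $\Z$. The complement of $W$ then splits into classes among which no modulus
occurs more than $y$ times.
\item \emph{Rough cofactors} (\S\ref{sec:upper}). A class of the partition with modulus $m$ is sieved from inside by
moduli $mk$, where $k$ has no prime factor up to $y$. These moduli are automatically distinct for distinct $m$. They can
be shared out so evenly that the unevenness costs less than half of the gain.
\end{enumerate}

\subsection{Organization and conventions}\label{sec:conv}
Section~\ref{sec:weight} defines the weight and bounds its moments, and \S\ref{sec:lower} deduces
Theorem~\ref{thm:A}(a). Section~\ref{sec:trees} constructs the partitions and computes what one of them gains, and
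\S\ref{sec:upper} proves Theorem~\ref{thm:A}(b). Section~\ref{sec:disc} comments on the form of the answer. The estimates
for smooth and rough numbers are in Appendix~\ref{app:num}.

The letters $p$ and $q$ denote primes. We write $P(n)$ and $P^-(n)$ for the largest and the least prime factor of $n>1$,
with $P(1)=1$. As usual $\omega(n)$ and $\tau(n)$ count the distinct prime factors and the divisors of $n$, and $v_p(n)$
is the exponent of $p$ in $n$. The integer $n$ is \emph{$y$-smooth} if $P(n)\le y$, and \emph{$y$-rough} if it has no
prime factor $\le y$. Implied constants are absolute, and $N$ is large. Every fixed power of $\log N$ is $e^{o(u)}$, and
$u=o(\log y)$ for the $y$ of Table~\ref{tab:par}; we use both facts without comment.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{@{}lll@{}}
Symbol & Value & Role (where used)\\\hline
$y$ & $N^{1/u}=e^{\Phi/2}$ & smoothness bound (\S\ref{sec:upper})\\
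$h$ & $1/\log N$ & least value of $K-1$ (\S\ref{sec:upper})\\
$g(n)$ & $2^{\omega(n)}\tau(n^2)$ & divisor weight (\S\ref{sec:weight})\\
$T$ & $\sum_{n>N}g(n)(\log P(n))^2/(nP(n))$ & total distortion (\S\ref{sec:weight})\\
$w$ & $\sum1/m$ over the $y$-smooth $m\in(N,(1+h)N]$ & mass removed outright (\S\ref{sec:upper})
\end{tabular}
\caption{Recurring quantities.}\label{tab:par}
\end{table}

\section{The weight and its moments}\label{sec:weight}

Let $S$ be a nonempty set of integers in $(N,X]$, and fix the classes $A_d$, $d\in S$. Put $M=\lcm S$ and identify
$\Z/M\Z$ with the product of the groups $\Z/p^{v_p(M)}\Z$, $p\mid M$. The \emph{coordinate $p$} of a point is its
component in the factor belonging to $p$. We write $\E$ for the uniform average over $\Z/M\Z$.

\emph{The weight.} For $p\mid M$ let $B_p$ be the union of the $A_d$ with $P(d)=p$. Membership in $B_p$ depends only on
the coordinates $\le p$. Let $\theta_p$ be the average of $\one_{B_p}$ over the coordinate $p$. It is a function of the
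coordinates $<p$. Define
\[
f_p=\begin{cases}(1-\one_{B_p})/(1-\theta_p)&\text{where }\theta_p\le\frac12,\\ 0&\text{where }\theta_p>\frac12,\end{cases}
\qquad F_{<p}=\prod_{q\mid M,\ q<p}f_q,\qquad F=\prod_{q\mid M}f_q .
\]
Then $F$ vanishes on every $A_d$. Moreover
\begin{equation}\label{eq:f}
0\le f_p\le\min(2,\,1+2\theta_p),\qquad\text{and the average of $f_p$ over the coordinate $p$ is }\one[\theta_p\le\tfrac12].
\end{equation}
For $d\in S$ let $d_{<q}$ be the largest divisor of $d$ composed of primes $<q$, and let $A_d^{<q}$ be the class modulo
$d_{<q}$ that contains $A_d$. The union bound gives
\begin{equation}\label{eq:union}
\theta_q\le\sum_{d\in S,\ P(d)=q}q^{-v_q(d)}\,\one_{A_d^{<q}} .
\end{equation}

All the error terms will be expressed by
\[
D_q=\sum_{P(a)<q}\ \sum_{\substack{n>N\\ P(n)=q}}\frac{2^{\omega(a)+\omega(n)}\gcd(a,n)}{an},\qquad D=\sum_q\frac{D_q}{q-1},
\]
where $a$ and $n$ run over positive integers and $q$ over all primes. These sums depend on $N$ only.

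\begin{lemma}\label{lem:D}
$D\ll T$.
\end{lemma}

\begin{proof}
Fix $q$ and $n$. The sum of $2^{\omega(a)}\gcd(a,n)/a$ over $P(a)<q$ is an Euler product over $p<q$. Its factor at $p$,
with $v=v_p(n)$, is
\[
1+2\sum_{i\ge1}p^{\min(i,v)-i}=1+2v+\frac2{p-1}\le(1+2v)\Bigl(1+\frac2{p-1}\Bigr).
\]
By Mertens' theorem the product is $\ll\tau(n^2)(\log q)^2$. Now sum over $n$ and $q$, using $q-1\ge q/2$.
\end{proof}

The next lemma is a crude bound for one class. Its first inequality is the analogue for our weight of the bound for the
distorted measure of a progression in \cite[\S3]{BBMST}.

\begin{lemma}[One class]\label{lem:class}
Let $q\mid M$, and let $A$ be a class modulo $a$, where $a\mid M$ and $P(a)<q$. Then
\[
\E[F_{<q}\one_A]\le\frac{2^{\omega(a)}}a,\qquad
\E[F_{<q}\one_A\theta_q]\le\sum_{\substack{n>N\\ P(n)=q}}\frac{2^{\omega(a)+\omega(n)}\gcd(a,n)}{an}.
\]
\end{lemma}

\begin{proof}
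Write $\one_A$ as a product of indicators, one for each coordinate. Average over the coordinates $p<q$ in decreasing
order. When the coordinate $p$ is reached, only $f_p$ and the indicator at $p$ depend on it. By \eqref{eq:f} their product
has average at most $1$ if $p\nmid a$, and at most $2p^{-v_p(a)}$ if $p\mid a$. This proves the first bound.

For the second, insert \eqref{eq:union}. If $n\in S$ and $P(n)=q$, then $A\cap A_n^{<q}$ is empty or a class modulo
$\lcm(a,n_{<q})=a\,n_{<q}/\gcd(a,n)$. This modulus has at most $\omega(a)+\omega(n)$ distinct prime factors. Apply the
first bound, and note that $q^{v_q(n)}n_{<q}=n$.
\end{proof}

\begin{lemma}[Second moment]\label{lem:second}
$\sum_{q\mid M}\E[F_{<q}\theta_q^2]\le D$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:union} to one of the two factors $\theta_q$, and write $d=aq^j$ with $a=d_{<q}$ and $j\ge1$. The moduli
are distinct, so each pair $(a,j)$ occurs at most once. Lemma~\ref{lem:class} gives
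$\E[F_{<q}\theta_q^2]\le\sum_{j\ge1}q^{-j}D_q=D_q/(q-1)$.
\end{proof}

In the first moment the factor $2^{\omega(a)}$ would be fatal. We let it enter only through the error term.

\begin{proposition}[First moment]\label{prop:first}
$\sum_{p\mid M}\E[F_{<p}\theta_p]\le H(S)+2D(1+\log X)$.
\end{proposition}

\begin{proof}
\emph{One modulus.} Fix $d\in S$. For the primes $q\mid M$ put
\[
U_q(d)=d_{<q}\,\E\bigl[F_{<q}\one_{A_d^{<q}}\bigr].
\]
At the least prime of $M$ this equals $1$. Let $q<q'$ be consecutive primes of $M$, and average over the coordinate $q$
in $U_{q'}(d)$. If $q\nmid d$, then \eqref{eq:f} gives $U_{q'}(d)\le U_q(d)$. If $q\mid d$, bound $f_q$ by $1+2\theta_q$,
which does not depend on the coordinate $q$. The indicator at $q$ has average $q^{-v_q(d)}=d_{<q}/d_{<q'}$, so
\[
U_{q'}(d)\le U_q(d)+2d_{<q}\,\E\bigl[F_{<q}\one_{A_d^{<q}}\theta_q\bigr].
\]
Adding these inequalities up to the prime $P(d)$, we obtain
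\begin{equation}\label{eq:tele}
U_{P(d)}(d)\le1+2\sum_{q\mid d}d_{<q}\,\E\bigl[F_{<q}\one_{A_d^{<q}}\theta_q\bigr].
\end{equation}

\emph{All moduli.} By \eqref{eq:union}, the sum in the statement is at most $\sum_{d\in S}U_{P(d)}(d)/d$. The term $1$
in \eqref{eq:tele} contributes $H(S)$. For the other terms fix $q$, and write each $d\in S$ divisible by $q$ as
$d=aq^jb$, with $a=d_{<q}$, $j=v_q(d)$ and $b\le X$. Then $d_{<q}/d=1/(q^jb)$, and each triple $(a,j,b)$ occurs at most
once. The second bound of Lemma~\ref{lem:class} depends on $d$ only through $a$, and its sum over $a$ is at most $D_q$. So
the prime $q$ contributes at most
\[
2D_q\sum_{j\ge1}q^{-j}\sum_{b\le X}\frac1b\le\frac{2D_q}{q-1}\,(1+\log X).\qedhere
\]
\end{proof}

\section{Convexity: proof of Theorem~\ref{thm:A}(a)}\label{sec:lower}

We return from the weight to the uniform measure by Jensen's inequality, as is done in \cite[\S3]{BBMST}.

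\begin{proposition}\label{prop:lower}
If $D\le\frac18$, then every set $S$ of integers in $(N,X]$ satisfies
\[
\delta^-(S)\ge\exp\bigl(-H(S)-22D(1+\log X)\bigr).
\]
\end{proposition}

\begin{proof}
We may assume $S\ne\emptyset$. Fix the classes $A_d$, and put $V=1+\log X$, so that $V\ge1$ and $H(S)\le V$.

\emph{The total weight.} Let $\mu=\E F$. By \eqref{eq:f},
\[
\E[F_{<q}f_q]=\E\bigl[F_{<q}\one[\theta_q\le\tfrac12]\bigr]\ge\E[F_{<q}]-4\,\E[F_{<q}\theta_q^2].
\]
Summing over $q$ and using Lemma~\ref{lem:second} gives $\mu\ge1-4D\ge\frac12$. Hence $1/\mu\le1+8D$ and $\mu\ge e^{-8D}$.

\emph{The entropy.} Where $F>0$ every $\theta_p$ is at most $\frac12$, and
\[
\log F=-\sum_{p\mid M}\log(1-\theta_p)\le\sum_{p\mid M}(\theta_p+\theta_p^2).
\]
Averaging over the coordinates $\ge p$ in decreasing order shows that
$\E[F(\theta_p+\theta_p^2)]\le\E[F_{<p}(\theta_p+\theta_p^2)]$. With the convention $0\log0=0$,
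Proposition~\ref{prop:first} and Lemma~\ref{lem:second} therefore give
\[
\E[F\log F]\le H(S)+3DV .
\]

\emph{Conclusion.} The uncovered set contains the set where $F>0$. Apply Jensen's inequality to the probability measure
with density $F/\mu$:
\[
\E\,\one[F>0]=\mu\,\E\Bigl[\frac F\mu\,e^{-\log F}\,\one[F>0]\Bigr]\ge\mu\exp\Bigl(-\frac{\E[F\log F]}\mu\Bigr).
\]
Finally $(H(S)+3DV)(1+8D)\le H(S)+8DV+6DV$, and $\mu\ge e^{-8DV}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}(a)]
By Lemmas~\ref{lem:D} and~\ref{lem:T}, $D\le\exp(-\Phi+O(u))$, which is less than $\frac18$ for large $N$. Apply
Proposition~\ref{prop:lower} with $X=KN$. We have $e^{-H(S)}\ge\alpha(S)$. Also $\log K\ge1/(2\log N)$, so
$1+\log X\ll(\log N)^2\log K$.
\end{proof}

\section{Partitions with smooth moduli}\label{sec:trees}

We begin with the averaging argument behind $\delta^-(S)\le\alpha(S)$ (see \cite[\S1]{FFKPY}), in a form that lets us
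combine several constructions.

\begin{lemma}[Random translates]\label{lem:product}
If $S$ is the disjoint union of $S_1,\dots,S_r$, then $\delta^-(S)\le\prod_i\delta^-(S_i)$. In particular
$\delta^-(S)\le\alpha(S)\le e^{-H(S)}$.
\end{lemma}

\begin{proof}
Take an optimal system of classes for each $S_i$. Translate these $r$ systems by independent uniform residues modulo
$\lcm S$. A given integer then escapes all of them with probability $\prod_i\delta^-(S_i)$, so some choice of the
translations leaves at most this density. For the second claim take the $S_i$ to be singletons.
\end{proof}

A \emph{partition} will mean a finite partition of $\Z$ into residue classes. We call these classes \emph{cells}, and
write $m_\Gamma$ for the modulus of a cell $\Gamma$. Thus $\sum_\Gamma1/m_\Gamma=1$.

\begin{lemma}[The partitions]\label{lem:partition}
For every prime $p$ there is a partition $\cP_p$ with the following properties.
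\begin{enumerate}[label=\textup{(\alph*)}]
\item Every cell has $P(m_\Gamma)=p$ and $m_\Gamma\le pN$.
\item No integer is the modulus of more than $p$ cells.
\item Every $m\in(N,2N]$ with $P(m)=p$ is the modulus of a cell.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cM$ be the set of integers $m$ with $P(m)=p$ and $m/P^-(m)\le N$. Make $\cM$ a tree with root $p$, in which the
parent of $m\ne p$ is $m/P^-(m)$. If $m\le N$, the children of $m$ are the numbers $mq$ with $q\le P^-(m)$. If $m>N$,
then $m$ has no children. In both cases $m$ has fewer than $P^-(m)$ children.

We attach to each $m\in\cM$ a class $R_m$ modulo $m/P^-(m)$, starting from $R_p=\Z$. Given $R_m$, split it into its
$P^-(m)$ classes modulo $m$. Give a different one of these to each child $mq$, as $R_{mq}$; this has the right modulus
because $P^-(mq)=q$. Declare the remaining classes to be cells.

The tree is finite, so the cells partition $\Z$. Their moduli lie in $\cM$, which gives (a). Each $m\in\cM$ is the
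modulus of at least one and at most $P^-(m)\le p$ cells. This gives (b). It also gives (c), since $m\le2N$ implies
$m/P^-(m)\le N$.
\end{proof}

For example, with $p=3$ and $N=8$ the tree is $\{3,6,9,12\}$. One choice of the cells is $0\bmod3$, $1\bmod6$,
$4,10\bmod12$ and $2,5,8\bmod9$.

The next lemma is the rigorous form of the balance in \S\ref{sec:plan}. The cells need not all be sieved with exactly
the same intensity, because a shortfall $\eps$ costs only $\eps^2$.

\begin{lemma}[The gain from one partition]\label{lem:gain}
Let $\cP$ be a partition with all moduli greater than $1$, let $\cW\subseteq\cP$, and let $c\ge0$. For each cell
$\Gamma\notin\cW$ let $\Lambda_\Gamma$ be a finite set of integers greater than $1$ with
\[
H(\Lambda_\Gamma)=c-\eps_\Gamma,\qquad0\le\eps_\Gamma\le1 .
\]
Suppose that the numbers $m_\Gamma$ with $\Gamma\in\cW$ and the numbers $m_\Gamma k$ with $\Gamma\notin\cW$,
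$k\in\Lambda_\Gamma$, are all distinct, and let $S$ be the set they form. Then
\[
\delta^-(S)\le\exp\Bigl(-H(S)-c\sum_{\Gamma\in\cW}\frac1{m_\Gamma}+\sum_{\Gamma\notin\cW}\frac{\eps_\Gamma^2}{m_\Gamma}\Bigr).
\]
\end{lemma}

\begin{proof}
Put $w'=\sum_{\Gamma\in\cW}1/m_\Gamma$ and $E_i=\sum_{\Gamma\notin\cW}\eps_\Gamma^i/m_\Gamma$ for $i=1,2$. Remove each
cell of $\cW$ with its own modulus. Any other cell $\Gamma=r+m_\Gamma\Z$ is a copy of $\Z$, in which a class modulo $k$
becomes a class modulo $m_\Gamma k$. By Lemma~\ref{lem:product}, the moduli $m_\Gamma k$ with $k\in\Lambda_\Gamma$ can be
used so that at most the proportion $e^{-c+\eps_\Gamma}$ of $\Gamma$ is left. Since $e^\eps\le1+\eps+\eps^2$ on $[0,1]$,
\[
\delta^-(S)\le e^{-c}\sum_{\Gamma\notin\cW}\frac{e^{\eps_\Gamma}}{m_\Gamma}\le e^{-c}(1-w'+E_1+E_2)\le\exp(-c-w'+E_1+E_2).
\]
The mass that was used is $H(S)=w'+c(1-w')-E_1$. Hence $-c-w'+E_1=-H(S)-cw'$.
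\end{proof}

\section{Rough cofactors: proof of Theorem~\ref{thm:A}(b)}\label{sec:upper}

In this section $K\ge1+h$, and a cell is a cell of one of the partitions $\cP_p$ with $p\le y$. All the moduli
$m_\Gamma$ are $y$-smooth and at most $yN$. Cells with the same modulus belong to the same partition, so there are at
most $y$ of them. By Lemma~\ref{lem:w} there is an absolute constant $C_1>0$ with
\begin{equation}\label{eq:w}
w\ge y^{-1}e^{-C_1u}.
\end{equation}

\begin{lemma}[Sharing]\label{lem:share}
Let $c>0$, and let $\mathcal K$ be a finite set of integers greater than $x\ge1$ with $H(\mathcal K)\ge yc$. Then
$\mathcal K$ contains $\lfloor y\rfloor$ disjoint subsets, each of mass at most $c$ and more than $c-1/x$.
\end{lemma}

\begin{proof}
Build the subsets one after another. Add unused elements to the current subset until the next one would take its mass
above $c$, or until none is left. Each subset has mass at most $c$, so mass at least $c$ is still unused when a new subset
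is begun. If the elements run out, its mass is exactly $c$. Otherwise its mass is more than $c-1/x$.
\end{proof}

\begin{proposition}[The cofactors]\label{prop:cof}
There are a number $c\ge y^{-1}e^{-O(u)}\log K$ and a set $\Lambda_\Gamma$ for every cell $\Gamma$ such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item every $k\in\Lambda_\Gamma$ is $y$-rough and greater than $1$, and $N<m_\Gamma k\le KN$;
\item different cells with the same modulus have disjoint sets $\Lambda_\Gamma$;
\item $H(\Lambda_\Gamma)=c-\eps_\Gamma$ with $0\le\eps_\Gamma\le1$, and
$\sum_\Gamma\eps_\Gamma^2/m_\Gamma\le\frac12cw$, the sum running over all cells.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Long intervals, $K\ge N^4$.} Put $c=\log K/(4y\log y)$, and let $\mathcal K$ be the set of $y$-rough integers in
$(N,K/y]$. By Lemma~\ref{lem:rough}(b), $H(\mathcal K)\ge yc$. For each modulus $m$, share out $\mathcal K$ among the
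cells of modulus $m$ by Lemma~\ref{lem:share} with $x=N$. Then (b) holds, and (a) holds because $m\le yN$. Also
$\eps_\Gamma\le1/N$. There are at most $y$ partitions, so the sum in (c) is at most $y/N^2$. By \eqref{eq:w} this is less
than $\frac12cw$.

\emph{Short intervals, $1+h\le K<N^4$.} Put $\sigma=\lambda/(2\log y)$, so that $N^{-\sigma}=y^{-1}$ and
$y^{2\sigma}=e^\lambda$. By Lemma~\ref{lem:rankin} with $z=y$ there is an absolute constant $C_2>0$ with
\begin{equation}\label{eq:C2}
y\sum_{P(m)\le y}\frac1m\Bigl(\frac{my^2}N\Bigr)^\sigma=e^\lambda\sum_{P(m)\le y}m^{\sigma-1}\le e^{C_2u}.
\end{equation}
Take
\[
c=y^{-1}e^{-(C_1+C_2+1)u}.
\]
This is large enough, because $\log K<4\log N$. For large $N$ we have $y^{-2}\le c\le1$ and $yc\le1/(2\log^2N)$.

If $m_\Gamma>N/y^2$, put $\Lambda_\Gamma=\emptyset$, so that $\eps_\Gamma=c$. If $m\le N/y^2$, let $\mathcal K$ be the set
of primes in $(N/m,(1+h)N/m]$. These primes exceed $y$, and $H(\mathcal K)\ge yc$ by Lemma~\ref{lem:rough}(a). Share them
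out among the cells of modulus $m$ by Lemma~\ref{lem:share} with $x=N/m$, so that $\eps_\Gamma\le m/N$. Then (a) and (b)
hold.

In both cases
\[
\eps_\Gamma^2\le c^2\Bigl(\frac{m_\Gamma y^2}N\Bigr)^\sigma .
\]
In the first case the bracket exceeds $1$. In the second it is at most $1$, and
$(m/N)^2=y^{-4}(my^2/N)^2\le c^2(my^2/N)^\sigma$. Each $y$-smooth integer is the modulus of at most $y$ cells. So by
\eqref{eq:C2} and \eqref{eq:w} the sum in (c) is at most
\[
c^2e^{C_2u}=c\,y^{-1}e^{-C_1u}\,e^{-u}\le\tfrac12cw.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}(b)]
Let $p\le y$. For each $m\in(N,(1+h)N]$ with $P(m)=p$, choose one cell of $\cP_p$ with modulus $m$; there is one by
Lemma~\ref{lem:partition}(c). Let $\cW_p$ be the set of the chosen cells. Over all $p\le y$, the densities of these cells
add up to $w$. With the sets $\Lambda_\Gamma$ of Proposition~\ref{prop:cof}, put
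\[
S_p=\{m_\Gamma:\ \Gamma\in\cW_p\}\cup\{m_\Gamma k:\ \Gamma\in\cP_p\setminus\cW_p,\ k\in\Lambda_\Gamma\}\subseteq(N,KN].
\]
An integer is in only one way the product of a $y$-smooth and a $y$-rough number, and the smooth factor of a member of
$S_p$ has largest prime factor $p$. Together with Proposition~\ref{prop:cof}(a) and (b), this shows that the numbers listed
in $S_p$ are distinct and that the sets $S_p$ are pairwise disjoint.

Apply Lemma~\ref{lem:gain} to each $S_p$. Combine these sets with each other, and with the remaining integers of $(N,KN]$,
by Lemma~\ref{lem:product}. By Proposition~\ref{prop:cof}(c),
\[
\delta(N,K)\le\exp\Bigl(-\sum_{N<d\le KN}\frac1d-cw+\tfrac12cw\Bigr)=K^{-1}\exp\bigl(-\tfrac12cw+O(1/N)\bigr).
\]
Finally $cw\ge y^{-2}e^{-O(u)}\log K=e^{-\Phi-O(u)}\log K$. Since $\log K\ge h/2$, this is at least $N^{-1/2}$ for large
$N$, and it absorbs the term $O(1/N)$.
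\end{proof}

\section{Discussion}\label{sec:disc}

\emph{Where $\sqrt2$ comes from.} Up to a factor $e^{O(u)}$, the exponent $\eta$ is the tail
\[
\sum_{n>N}\frac1{nP(n)}
\]
of a series of the kind studied by Erd\H os, Ivi\'c and Pomerance \cite{EIP}. Indeed, this tail is $\ll T$ and at least
$w/y$. The two halves of the proof give the same reason for it. A removed class modulo $n$ has density $1/n$. To keep
later classes away from it one has to fill the rest of $\Z$ evenly, and on the way there are up to $P(n)$ cells competing
for the multiples of a single modulus. So only a fraction $1/P(n)$ of the later mass profits from the removal.

\emph{Disjoint classes.} The most obvious way to beat a random choice is to make the classes disjoint. A disjoint family
of small mass $w'$ gains about $w'^2/2$ in the exponent. The construction of de la Bret\`eche, Ford and Vandehey
\cite{BFV} gives $NL^{-1+o(1)}$ disjoint classes with distinct moduli up to $N$, which is more than Croot's
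$NL^{-\sqrt2+o(1)}$. The corresponding gain is nevertheless only $L^{-2+o(1)}$. For our problem it is better to keep the
largest prime small, and to let the classes that are not disjoint do most of the work.

\emph{The role of $K$.} In Theorem~\ref{thm:A}(a) the loss is measured by $\log K$ rather than by the mass of $S$. Some
dependence on the size of the moduli is unavoidable. By \cite[\S10]{BBMST} there are sets of arbitrarily large moduli with
$H(S)<1$ for which $\delta^-(S)$ is as small as we please.

\emph{Questions.} The factor $e^{O(u)}$ comes from divisor weights, and we have not tried to determine it. Is
$\eta=\exp(-\Phi+(\kappa+o(1))u)$ for some constant $\kappa$, and is $\kappa$ the same for bounded and for very large $K$?
What replaces $\eta$ when each modulus may be used $s$ times? Complete coverings exist once $s$ reaches $L$
\cite[Theorem~5]{FFKPY}, so the answer has to change its form somewhere below that point.

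\appendix

\section{Smooth and rough numbers}\label{app:num}

We use the theorems of Chebyshev and Mertens, and the prime number theorem with error $O(x/\log^4x)$; see \cite{MV}. The
upper bounds below follow Rankin's method \cite{Rankin}. Note that $(\log y)^2=\frac12\lambda\log N$ and
$e^{\lambda}=\log N\log\log N$.

\begin{lemma}\label{lem:rankin}
Let $y^{1/2}\le z\le N$ and $\sigma=\lambda/(2\log z)$. Then $\sigma\le\frac14$, and
\[
\sum_{P(n)\le z}g(n)\,n^{\sigma-1}\le e^{O(u)},\qquad
\sum_{\substack{n>N\\ P(n)\le z}}\frac{g(n)}n\le\exp\Bigl(-\frac{(\log y)^2}{\log z}+O(u)\Bigr).
\]
\end{lemma}

\begin{proof}
For large $N$, $\sigma\le\lambda/\log y\le\frac14$. The function $g$ is multiplicative with $g(p^j)=4j+2$. So the first
sum is a product over $p\le z$ of factors $1+O(p^{\sigma-1})$, and we need $\sum_{p\le z}p^{\sigma-1}\ll u$. The primes
$p\le\sqrt z$ have $p^\sigma\le e^{\lambda/4}$, and contribute $\ll e^{\lambda/4}\log\log N\ll u$. By Chebyshev's bound
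and partial summation, the others contribute
\[
\ll\frac1{\log z}\Bigl(z^\sigma+\int_{\sqrt z}^zt^{\sigma-1}\,dt\Bigr)\ll\frac{z^\sigma}{\sigma\log z}=\frac{2e^{\lambda/2}}\lambda\ll u .
\]
The second sum is at most $N^{-\sigma}$ times the first, and $\sigma\log N=(\log y)^2/\log z$.
\end{proof}

\begin{lemma}\label{lem:T}
$T\le y^{-2}e^{O(u)}=\exp(-\Phi+O(u))$.
\end{lemma}

\begin{proof}
Split the sum according to $P(n)$. The terms with $P(n)\le y^{1/2}$ contribute at most $y^{-2}e^{O(u)}$, by
Lemma~\ref{lem:rankin} with $z=y^{1/2}$. Cover $(y^{1/2},y^3]$ by $O(\log y)$ intervals $(z/2,z]$ with
$y^{1/2}\le z\le2y^3$. By the same lemma, the terms with $P(n)$ in one of them contribute at most
\[
2(\log z)^2\exp\Bigl(-\log z-\frac{(\log y)^2}{\log z}+O(u)\Bigr)\le y^{-2}e^{O(u)},
\]
since $\log z+(\log y)^2/\log z\ge2\log y$. Finally, by Mertens' theorem,
\[
\sum_{P(n)=p}\frac{g(n)}n\ll\frac1p\prod_{q<p}\Bigl(1+\frac6q+O\Bigl(\frac1{q^2}\Bigr)\Bigr)\ll\frac{(\log p)^6}p .
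\]
So the terms with $P(n)>y^3$ contribute $\ll\sum_{p>y^3}(\log p)^8/p^2\ll y^{-2}$.
\end{proof}

Let $\Psi(x,z)$ be the number of $z$-smooth integers up to $x$. Canfield, Erd\H os and Pomerance
\cite[Theorem~3.1]{CEP} proved a lower bound which implies that, for an absolute constant $C_0$ and all $x\ge1$ and
$v\ge3$,
\begin{equation}\label{eq:CEP}
\Psi(x,x^{1/v})\ge x\exp\bigl(-v(\log v+\log\log v+C_0)\bigr).
\end{equation}

\begin{lemma}\label{lem:w}
$w\ge y^{-1}e^{-O(u)}$.
\end{lemma}

\begin{proof}
We have $\log u=\frac12(\log\log N-\log\log\log N)+O(1)$ and $\log\log u=\log\log\log N+O(1)$. Hence
$u(\log u+\log\log u)=\frac12u\lambda+O(u)=\log y+O(u)$. Put $B=\lceil\log N\rceil$. Since $(N/B)^{1/u}\le y$,
\eqref{eq:CEP} with $v=u$ gives
\[
\Psi(N/B,y)\ge Ny^{-1}e^{-O(u)}.
\]
Given a $y$-smooth $m_0\le N/B$, choose $j\ge0$ with $m_1=2^jm_0\in(N/(2B),N/B]$, and put $k=\lfloor N/m_1\rfloor+1$.
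Then $k\le2B\le y$. So $m=km_1$ is $y$-smooth, and $N<m\le N+N/B\le(1+h)N$. The number $m_0$ is determined by $m$, $j$
and $k$, so each $m$ arises $O(\log^2N)$ times. Each contributes at least $1/(2N)$ to $w$.
\end{proof}

\begin{lemma}\label{lem:rough}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $y^2\le x\le N$, then $\sum_{x<p\le(1+h)x}1/p\ge1/(2\log^2N)$.
\item If $K\ge N^4$, then the $y$-rough integers in $(N,K/y]$ have mass at least $\log K/(4\log y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Here $h\ge(\log x)^{-2}$. By the prime number theorem the interval contains $(1+o(1))hx/\log x$ primes. So the sum is
at least $(1+o(1))h/\log N$.

(b) Every integer is a $y$-smooth number times a $y$-rough one. So, by Mertens' theorem, the $y$-rough integers up to
$K/y$ have mass at least
\[
\log(K/y)\prod_{p\le y}\Bigl(1-\frac1p\Bigr)=(e^{-\gamma}+o(1))\frac{\log K}{\log y},
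\]
where $\gamma$ is Euler's constant. Those up to $N$ have mass at most
\[
\prod_{y<p\le N}\Bigl(1-\frac1p\Bigr)^{-1}=(1+o(1))\frac{\log N}{\log y}\le\Bigl(\frac14+o(1)\Bigr)\frac{\log K}{\log y}.
\]
Subtract, and use $e^{-\gamma}>0.56$.
\end{proof}

\end{document}
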